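\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Fluctuations of quenched large deviations]{Polynomial fluctuations of quenched large deviations for random walks in random environments in dimensions two and higher}
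\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37, 60F10, 82C41}
\keywords{Random walk, random environment, large deviations, fluctuation exponent, strong disorder, Doob h-transform}

\begin{abstract}
A nearest-neighbor walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$ has a quenched rate function $I_q$ and an averaged one $I_a$. In a region where the two agree, Yilmaz built harmonic functions out of quenched exponential moments $h_n(\theta,\omega)$ of the place and time at which the walk reaches a target at distance of order $n$. His key estimate bounds these moments in $L^2$. We study them where the rate functions differ.

Let $d\ge2$. Let $\theta$ be a tilt that does not minimize the quenched logarithmic moment generating function and that selects only velocities with $I_a<I_q$. We prove that for every $\eps>0$ there is a $c>0$ such that, for large $n$, no interval of length $n^c$ contains $\log h_n(\theta,\cdot)$ with probability greater than $\eps$. In particular, the fluctuation exponent is positive in every dimension. No ballisticity, smoothness or curvature hypothesis is made. The proof modifies the environment at polynomially many sites of the h-transformed path, at a bounded cost in likelihood.
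\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Write $U$ for the set of the $2d$ unit vectors of $\Z^d$, and $|\cdot|$ for the $\ell^1$ norm. An \emph{environment} $\omega$ attaches to each site $x$ a probability vector $\omega_x=(\pi(x,x+z))_{z\in U}$. The \emph{random walk in a random environment} (RWRE) is the Markov chain $(X_k)_{k\ge0}$ with these transition probabilities. Its law from $x$ is the \emph{quenched} law $P_x^\omega$. The environment has law $\PP$, and $P_x:=\PP\otimes P_x^\omega$ is the \emph{averaged} law. The corresponding expectations are $E_x^\omega$, $\EE$ and $E_x$. Our standing assumption is that
\begin{equation}\label{standing}
d\ge2,\quad\text{the $\omega_x$ are i.i.d.},\quad\text{and $\pi(x,x+z)\ge\delta$ for a constant $\delta>0$.}
\end{equation}
The letters $C$ and $c$ denote positive constants that may change from line to line.

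\subsection{Summary of results}
Here is an informal account. Section~\ref{sec:previous} has the references, and Section~\ref{sec:results} has the exact statements.

\subsubsection{Summary of previous results}
The velocity $X_n/n$ satisfies a large deviation principle (LDP) under both laws, with rate functions $I_q\ge I_a$. For ballistic walks in $d\ge4$ they agree on an open set. There, suitably normalized quenched exponential moments stay bounded in $L^2(\PP)$ and produce a harmonic function, whose h-transform describes the conditioned walk.

Every nondegenerate model also has velocities with $I_a<I_q$. At those, the logarithms of the same moments are expected to fluctuate polynomially, as in the Kardar--Parisi--Zhang (KPZ) class. This has been proved for an integrable planar model, and for planar walks conditioned to stay close to an axis. In high dimensions the answer is less clear, because the analogous model on a tree has bounded fluctuations.

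\subsubsection{Summary of our results}
We prove a polynomial lower bound on these fluctuations in every dimension $d\ge2$ and for every law satisfying \eqref{standing}. It holds at each nonminimizing tilt for which the rate functions differ at the selected velocities. The bound applies to typical fluctuations, and it makes the probability of every short interval small.

\section{Previous results on large deviations for RWRE}\label{sec:previous}

\subsection{The quenched and the averaged LDP}
Let $\mathcal D:=\{\xi\in\mathbb R^d:|\xi|\le1\}$. The quenched half of the next theorem was first obtained by Zerner \cite{Zerner} for nestling walks.

\begin{theorem}[Varadhan \cite{Varadhan}]\label{thm:ldp}
Assume \eqref{standing}. For $\PP$-a.e.\ $\omega$, the laws of $X_n/n$ under $P_o^\omega$ satisfy the LDP with a deterministic convex rate function $I_q$. Under $P_o$ they satisfy the LDP with a convex rate function $I_a\le I_q$. Both functions are finite exactly on $\mathcal D$.
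\end{theorem}

Since $\mathcal D$ is a polytope, both are continuous on it \cite[Theorem~10.2]{Rockafellar}. Compactness then gives the following uniform bounds. For each $\eps>0$, almost surely, for all large $k$, all $x\in\Z^d$ and all $\xi\in\mathcal D$,
\begin{gather}
P_o^\omega(X_k=x)\le e^{-kI_q(x/k)+\eps k},\label{upper}\\
P_o^\omega(|X_k-k\xi|\le\eps k)\ge e^{-kI_q(\xi)-\eps k},\qquad
P_o(|X_k-k\xi|\le\eps k)\ge e^{-kI_a(\xi)-\eps k}.\label{lower}
\end{gather}

The logarithmic moment generating functions $\Lambda_q$ and $\Lambda_a$ are the convex conjugates of $I_q$ and $I_a$. The subdifferential $\partial\Lambda_q(\theta)$ is the set of maximizers of $\xi\mapsto\ip\theta\xi-I_q(\xi)$. We call its elements the velocities \emph{selected} by $\theta$. For Lebesgue-a.e.\ $\theta$ there is only one. Put
\begin{equation}\label{lambdao}
\lambda_o:=\min_{\theta\in\mathbb R^d}\ \max_{p}\ \log\sum_{z\in U}p(z)e^{\ip\theta z},
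\end{equation}
where $p$ ranges over the support of $\omega_0$, and let $\theta_o$ attain the minimum. Clearly $\Lambda_q(\theta_o)\le\lambda_o$. In fact $\lambda_o=-I_q(0)=\min\Lambda_q$ by \cite{Varadhan}.

\subsection{Comparing the rate functions}
When $d\ge4$ and Sznitman's condition (\textbf T) holds, $I_q=I_a$ on an open set \cite{YilmazEq}. Equality also holds on compact subsets of the interior of $\mathcal D\setminus\{0\}$ when $d\ge4$ and the disorder is low enough \cite{BMRS}. On the other hand, $I_a(z)<I_q(z)$ for each $z\in U$ such that $\pi(0,z)$ is not constant \cite[Proposition~4]{YilmazEq}. For $d=2,3$ there are examples in which the functions differ arbitrarily close to the true velocity \cite{YZ}.

In the setting of \cite{YilmazEq}, Yilmaz \cite{YilmazH} considers the quenched expectation of $\exp\{\ip\theta{X_{H_n}}-\Lambda_a(\theta)H_n\}$ on a regeneration event, where $H_n$ is the hitting time of level $n$. He shows that it is bounded in $L^2(\PP)$ and that its mean stays away from zero. Its Ces\`aro limit points are positive harmonic functions, and the resulting h-transform gives the minimizers of both variational formulae. He asks how much of this picture survives under weaker hypotheses.

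\subsection{Fluctuations}
Barraquand and Corwin \cite{BC} prove Tracy--Widom fluctuations of order $n^{1/3}$ for quenched large deviation probabilities of the directed Beta walk in $1+1$ dimensions. Groisman, Ram\'irez, Saglietti and Zaninovich \cite{GRSZ} prove KPZ universality near the axis for a general class of walks on $\Z^2$. For a fixed interior velocity and a general law satisfying \eqref{standing}, we know of no published divergent lower bound.

The closest methods come from first-passage percolation and directed polymers. In the plane, they give lower bounds of order $\sqrt{\log n}$, and of order nearly $n^{1/8}$ in directions of curvature; see \cite{NP,Chatterjee,BatesChatterjee,Elboim}. These arguments perturb the environment in a deterministic region and give no divergence when $d\ge3$. On trees, the free energy has bounded fluctuations even at strong disorder \cite{DS}.

\section{Our results}\label{sec:results}

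\subsection{Polynomial fluctuations}

\begin{definition}\label{def:strong}
A tilt $\theta\in\mathbb R^d$ is \emph{strongly disordered} if $\Lambda_q(\theta)>\lambda_o$ and $I_a(\xi)<I_q(\xi)$ for every $\xi\in\partial\Lambda_q(\theta)$.
\end{definition}

Fix such a $\theta$, fix $\xi\in\partial\Lambda_q(\theta)$, and put $\vartheta:=\theta-\theta_o$. Then $\ip\vartheta\xi\ge\Lambda_q(\theta)-\Lambda_q(\theta_o)>0$. We allow either of the targets
\[
A_n:=\{x\in\Z^d:\ip\vartheta x\ge n\ip\vartheta\xi\}\qquad\text{or}\qquad A_n:=\{[n\xi]\},
\]
where $[\cdot]$ is the coordinatewise integer part. Let $H_n$ be the hitting time of $A_n$, and define
\begin{equation}\label{hn}
h_n(\theta,\omega):=E_o^\omega\big[\exp\{\ip\theta{X_{H_n}}-\Lambda_q(\theta)H_n\},\,H_n<\infty\big].
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{standing}, and let $\theta$ be strongly disordered. For every $\eps>0$ there is a $c>0$ such that, for all large $n$,
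\[
\sup_{t\in\mathbb R}\PP\big(t\le\log h_n(\theta,\cdot)\le t+n^c\big)\le\eps.
\]
In particular, the variance of $\log h_n(\theta,\cdot)$ is at least a positive power of $n$.
\end{theorem}

So no deterministic centering makes $\log h_n$ tight along any subsequence, and the construction of \cite{YilmazH} fails by a factor of at least $\exp\{n^c\}$. The theorem has a consequence for the large deviation probabilities at a fixed time.

\begin{corollary}\label{cor:fixed}
Under the same assumptions, there are $p<\infty$, $c>0$ and times $k_n$ such that $\dist([n\xi]/k_n,\partial\Lambda_q(\theta))\to0$ and, for all large $n$,
\[
\big\|\log P_o^\omega(X_{k_n}=[n\xi])-\EE\log P_o^\omega(X_{k_n}=[n\xi])\big\|_{L^p(\PP)}\ge n^c.
\]
\end{corollary}

\subsection{A result on killed walks}
Theorem~\ref{thm:main} comes from a statement about general substochastic kernels. Let $\kappa\in(0,1)$, and let the \emph{rows} $w(x,\cdot)$, $x\in\Z^d$, be i.i.d.\ with
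\begin{equation}\label{rows}
w(x,z)\ge\kappa\quad\text{for all }z\in U,\qquad\sum_{z\in U}w(x,z)\le e^{-\kappa}.
\end{equation}
The weight of a path is the product of $w$ over its steps. For a nonempty set $A\subset\Z^d$, let $Z(x)$ be the total weight of the paths from $x$ that end at their first visit to $A$. Put $Z:=Z(0)$ and $N:=\dist(0,A)$. Let $Z^y$ be the value of $Z$ after the row at $y$ is replaced by an independent copy. For an interval $I$, set
\[
\cE(I):=\sum_{y\in\Z^d}\EE\big[(\log Z^y-\log Z)^2,\ \log Z\in I\big].
\]

\begin{theorem}\label{thm:killed}
Assume \eqref{rows}. For every $\rho>0$ there is a $c=c(d,\kappa,\rho)>0$ such that $\cE(I)<\rho N$ whenever $N\ge1/c$ and $I$ has length at most $N^c$.
\end{theorem}

For RWRE we take $A=A_n$ and
\begin{equation}\label{wrwre}
w(x,z):=\pi(x,x+z)\exp\{\ip{\theta_o}z-\Lambda_q(\theta)\}.
\end{equation}
By \eqref{lambdao} and $\Lambda_q(\theta)>\lambda_o$, condition \eqref{rows} holds for some $\kappa$. Moreover,
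\begin{equation}\label{hZ}
cn\le N\le Cn\qquad\text{and}\qquad\big|\log h_n(\theta,\omega)-\log Z-n\ip\vartheta\xi\big|\le C.
\end{equation}

\begin{proposition}\label{prop:influence}
Assume \eqref{standing}, let $\theta$ be strongly disordered, and let $w$ be as in \eqref{wrwre}. For every $\eps_o>0$ there are $\rho>0$ and $C_o<\infty$ such that, for all large $n$, every interval $I$ with $\PP(\log Z\in I)\ge\eps_o$ satisfies $\cE(I+[-C_o,C_o])\ge\rho n$.
\end{proposition}

\subsection{Some questions and comments}
\begin{enumerate}
\item Strongly disordered tilts exist for every nondegenerate law, in every dimension. Choose $z\in U$ with $\pi(0,z)$ not constant. By continuity, $I_a<I_q$ near $z$. Since $I_q$ is bounded on $\mathcal D$, all large $\theta$ in a narrow open cone around $z$ select only velocities near $z$.

\item Some disorder condition is needed. If $\lambda_o<0$, then $\theta=0$ satisfies $\Lambda_q(\theta)>\lambda_o$, while $h_n(0,\cdot)=1$ for the half-space target. Definition~\ref{def:strong} implies $\Lambda_q(\theta)<\Lambda_a(\theta)$. Conversely, suppose that $\Lambda_q(\theta)<\Lambda_a(\theta)$ and that $I_q$ is differentiable at a selected velocity $\xi$. If $I_a(\xi)=I_q(\xi)$, every subgradient of $I_a$ at $\xi$ would be one of $I_q$, hence equal to $\theta$, and this would give $\Lambda_a(\theta)=\Lambda_q(\theta)$. Thus Theorem~\ref{thm:main} covers all nonminimizing tilts with $\Lambda_q<\Lambda_a$, except possibly some that select a corner of $I_q$. We do not exclude such corners.

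\item Our exponent is small and depends on $\theta$, $\PP$ and $\eps$. By \eqref{conc} below, the true exponent is at most $1/2$. At fixed times we obtain only the moment bound of Corollary~\ref{cor:fixed}. We do not address uniqueness of the minimizers in the quenched variational formula.

\item Several ingredients are borrowed. Deducing fluctuations from a coupling that moves a random variable while roughly preserving its law is the method of Chatterjee \cite{Chatterjee}. Local surgery along an optimal path goes back to van den Berg and Kesten \cite{vdBK}. Junk and Lacoin \cite{JL} exploit the many possible locations of a rare favorable event along a polymer, and this suggested the random placement in Section~\ref{sec:plant}. The telescoping of entropies over scales and Lemma~\ref{lem:ratios} are in the spirit of \cite{BDKY}. That a gap between quenched and annealed free energies forces localization is known for polymer endpoints \cite{CH,CSY}.
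\end{enumerate}

Section~\ref{sec:plant} proves an abstract theorem on modifying an environment along a sampled path. Section~\ref{sec:killed} deduces Theorem~\ref{thm:killed} from it. Section~\ref{sec:rwre} proves the remaining statements.

\section{Proof of a planting theorem}\label{sec:plant}

\subsection{The setting}
Let $\eta=(\eta_1,\dots,\eta_M)$ have independent coordinates in standard Borel spaces, with joint law $\mathbf P$. Let $\Gamma$ be a countable set of sequences $\gamma=(\gamma_1,\dots,\gamma_M)$. Let $P^\eta$ be a probability on $\Gamma$ that is measurable in $\eta$ and charges every point. For $1\le s<M$, let $x_s$ be a function of $\gamma_s$, and let $x_0$ and $x_M$ be constants. Put
\[
\zeta:=(\eta,\gamma),\qquad\mu:=\mathbf P\otimes P^\eta,\qquad\cF_{r,t}:=\sigma(\gamma_{\le r},\eta_{\le t}),\qquad\cF_t:=\cF_{t,t}.
\]
We write $\mu[\cdot]$ for expectation. Expressions such as $P^\eta(x_s\mid x_t)$ and $\mu(x_s\mid\eta_{\le t})$ stand for the conditional probability of the value that occurs, so they are functions of $\zeta$.

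For each $s$ and each value of $\gamma_s$, we are given a measurable involution of the state space of $\eta_s$ that preserves its law. We call it the \emph{swap} at $s$. For $\Phi\subset\{1,\dots,M\}$, let $\zeta^\Phi=(\eta^\Phi,\gamma)$ result from performing the swaps at all $s\in\Phi$. The map $\zeta\mapsto\zeta^\Phi$ preserves $\mathfrak m:=\mathbf P\otimes(\text{counting measure})$. We are also given a set $\cA(\zeta)$ of \emph{admissible} indices. We assume the following, for a constant $K\ge1$.
\begin{itemize}
\item[(A1)] Each $x_s$ takes at most $M^K$ values. Under $P^\eta$, the sequences $\gamma_{\le s}$ and $\gamma_{>s}$ are independent given $x_s$. The conditional law of $\gamma_{\le s}$ given $x_s$ depends only on $\eta_{\le s}$. We put $p_s(\zeta):=P^\eta(\gamma_{\le s}\mid x_s)$.
\item[(A2)] If $\Phi\subset[1,s]$ and $s<t$, then $(\gamma_{s+1},\dots,\gamma_t)$ has the same conditional law given $(x_s,x_t)$ under $P^\eta$ and under $P^{\eta^\Phi}$.
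\item[(A3)] $\{s\in\cA\}\in\cF_s$, and $\mu[\log^+(p_s(\zeta)/p_s(\zeta^{\{s\}}))]\le K$.
\item[(A4)] For $s\le t$ we have $\mu[Y_{s,t}]\le K$, where
\[
Y_{s,t}(\zeta):=\max_{\Phi\subset\cA(\zeta)\cap[1,s]}\log\frac{P^\eta(x_s\mid x_t)}{P^{\eta^\Phi}(x_s\mid x_t)}\ \ge0.
\]
\end{itemize}
Condition (A4) says that admissible swaps, however many, rarely make the sampled path much less likely to be chosen later. Note that $p_M$ is the density of $\mu$ with respect to $\mathfrak m$.

\begin{theorem}\label{thm:plant}
For all $K\ge1$ and $\rho\in(0,1)$ there is a $\sigma\in(0,1)$ with the following property. Let $\tau\in(0,\sigma]$ and $M\ge M_0(K,\rho,\tau)$. Assume \textup{(A1)--(A4)}, and let $\cG(\zeta)\subset\cA(\zeta)$ be measurable with $\mu[|\cG|]\ge\rho M$. Then one can construct $\zeta\sim\mu$, a random set $\Phi\subset\cA(\zeta)$ and an event $F$ such that
\[
\sP(F)\ge\sigma,\qquad M^{\sigma\tau}\le|\Phi\cap\cG(\zeta)|\le|\Phi|\le M^\tau\ \text{ on }F,\qquad\sP(F,\ \zeta^\Phi\in\cdot\,)\le\sigma^{-1}\mu.
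\]
\end{theorem}

The proof is a recursion over scales. If a modification is expensive, then it can be detected, and placing it at random lowers its cost. If it is cheap, then it can be doubled. The cost is bounded below, so doubling is possible at most scales.

\subsection{Schemes and their cost}
A \emph{scheme} on $(a,b]$ consists of a countable set of labels $\ell$, sets $\Phi_\ell\subset(a,b]$, and two $\cF_b$-measurable kernels. The first is a probability kernel $k(\zeta,\ell)$ that vanishes unless $\Phi_\ell\subset\cA(\zeta)$. The second is a subprobability kernel $\hat k(\zeta,\ell)$, called the \emph{decoder}. To run the scheme, draw $\zeta$ from $\mu$, draw $\ell$ from $k(\zeta,\cdot)$, and set $\zeta':=\zeta^{\Phi_\ell}$. We write $\sP$ and $\sE$ for such experiments. For $t\ge b$, define
\begin{equation}\label{chi}
\chi_t:=\log\frac{p_t(\zeta)\,k(\zeta,\ell)}{p_t(\zeta')\,\hat k(\zeta',\ell)}.
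\end{equation}
The \emph{cost} of the scheme is $\sE\chi_b$.

\begin{lemma}\label{lem:cost}
The following hold with any subprobability kernel as $\hat k$ in \eqref{chi}.
\begin{enumerate}
\item[(a)] If $b\le s\le t$, then $\chi_t\le\chi_s+Y_{s,t}(\zeta)$ at every $(\zeta,\ell)$ with $k(\zeta,\ell)>0$.
\item[(b)] $\sP(\chi_M\le y,\ \zeta'\in\cdot\,)\le e^y\mu$ for every real $y$.
\item[(c)] $\sE\chi_b^-\le K+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1), $p_t=p_s\,P^\eta(x_s\mid x_t)\,P^\eta(\gamma_{s+1},\dots,\gamma_t\mid x_s,x_t)$. By (A2), the last factor is the same at $\zeta$ and $\zeta'$. This gives (a). On $\{\chi_M\le y\}$ we have $p_M(\zeta)k(\zeta,\ell)\le e^yp_M(\zeta')\hat k(\zeta',\ell)$. Integrate against $\mathfrak m$, change variables to $\zeta'$, and sum over $\ell$ to get (b). Part (b) gives $\sE\chi_M^-\le1$, and (c) follows from (a) and (A4).
\end{proof}

\subsection{Expensive schemes can be detected}\label{sec:test}
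Consider a scheme on $(a,a+n]$, where $n\le a$ and $a+3n<M$. In this subsection,
\[
s:=a-n,\qquad b:=a+n,\qquad r:=a+2n,\qquad t:=a+3n.
\]
Let $\Pi(\zeta):=\mu(x_r\mid\eta_{\le t})$. On $\cF_{r,t}$, the measure $\mu$ has density $p_r\Pi$ with respect to the product of $\mathbf P$ and counting measure on the values of $\gamma_{\le r}$. Hence the law of $\zeta'$ on $\cF_{r,t}$ has $\mu$-density
\[
W(\zeta'):=\sum_\ell\frac{(p_r\Pi)((\zeta')^{\Phi_\ell})\,k((\zeta')^{\Phi_\ell},\ell)}{(p_r\Pi)(\zeta')}.
\]
Let $\tilde k(\zeta',\ell)$ be the $\ell$th term divided by $W(\zeta')$, or zero if $W(\zeta')=0$. This is an $\cF_t$-measurable subprobability kernel. Define
\[
S:=\log\Pi-\log\frac{\mu(x_s\mid\eta_{\le a})\,P^\eta(x_r\mid x_b,x_t)}{P^\eta(x_s\mid x_a)}.
\]
By (A1) and (A2), $S$ is $\cF_t$-measurable, and the subtracted term is unchanged by swaps in $(a,b]$. Therefore
\begin{equation}\label{chitilde}
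\tilde\chi:=\log\frac{p_r(\zeta)\,k(\zeta,\ell)}{p_r(\zeta')\,\tilde k(\zeta',\ell)}=\log W(\zeta')+S(\zeta')-S(\zeta).
\end{equation}
Given a threshold $y_0$, put
\[
E:=\{\log W>y_0\}\cup\{|S|>y_0\}\in\cF_t,\qquad\beta:=\sP(\tilde\chi>3y_0).
\]
By \eqref{chitilde} and Markov's inequality,
\begin{equation}\label{alarm}
\sP(\zeta'\in E)\ge\beta-\mu(E),\qquad\mu(E)\le e^{-y_0}+\mu[|S|]/y_0.
\end{equation}

To bound $S$, write $\mathsf H$ for conditional entropy under $\mu$. For $i\le j$, set
\[
f(i,j):=\mathsf H(x_i\mid\eta_{\le j}),\qquad g(i,j):=\mathsf H(x_i\mid x_j,\eta).
\]
Both lie in $[0,K\log M]$. The first decreases in $j$, and the second increases in $j$ by (A1).

\begin{lemma}\label{lem:signal}
We have
\begin{align*}
\mu[|S|]\le6&+\big[f(s,a)-f(s,t)\big]+\big[g(s,r)-g(s,a)\big]\\
&+\big[f(r,t)-f(s,t)+g(s,r)+g(b,t)-g(b,r)-g(r,t)\big].
\end{align*}
\end{lemma}

\begin{proof}
By (A1), $\mu(x_s\mid x_r,\eta_{\le t})=P^\eta(x_s\mid x_r)$. Bayes' rule then gives $S=i_1+i_2-i_3$, where
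\[
i_1:=\log\frac{\mu(x_s\mid\eta_{\le t})}{\mu(x_s\mid\eta_{\le a})},\qquad
i_2:=\log\frac{P^\eta(x_s\mid x_a)}{P^\eta(x_s\mid x_r)},\qquad
i_3:=\log\frac{P^\eta(x_r\mid x_b,x_t)}{\mu(x_r\mid x_s,\eta_{\le t})}.
\]
By the Markov property, the numerator of $i_2$ equals $P^\eta(x_s\mid x_a,x_r)$, and that of $i_3$ equals $P^\eta(x_r\mid x_s,x_b,x_t)$. So in each ratio the numerator conditions on more than the denominator. Hence $\mu[e^{-i_j}]\le1$, and $\mu[|i_j|]\le\mu[i_j]+2$.

The means of $i_1$ and $i_2$ are the first two brackets. The mean of $i_3$ is the third, because the chain rule gives
\begin{align*}
\mathsf H(x_r\mid x_s,\eta_{\le t})&=f(r,t)+g(s,r)-f(s,t),\\
\mathsf H(x_r\mid x_b,x_t,\eta)&=g(r,t)+g(b,r)-g(b,t).\qedhere
\end{align*}
\end{proof}

\subsection{From one scale to the next}
Let $B$ be an even integer and $y_0\ge1$. Put
\[
y_1:=7y_0+y_0e^{4y_0},\qquad\alpha:=(y_1+\log B+K+1)^{-1}.
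\]
For a run of a scheme, let $u:=|\Phi_\ell\cap\cG(\zeta)|$. We attach five more numbers to a scheme besides $\beta$:
\[
\mathsf c:=\text{its cost},\quad\mathsf e:=\mu(E),\quad\mathsf g:=\sE\log(1+u),\quad\mathsf q:=\sP(u\ge1),\quad\mathsf v:=\sE|\Phi_\ell|.
\]

\begin{lemma}\label{lem:step}
Let $a\ge n$ and $b':=a+3Bn<M$. For $1\le i\le B$, let a scheme of finite cost be given on $(a_i,a_i+n]$, where $a_i:=a+3(i-1)n$. Denote averages over $i$ by bars. Then there is a scheme on $(a,b']$ with
\begin{align}
\mathsf c&\le\bar{\mathsf c}+K+3-(\bar\beta-B\bar{\mathsf e})\log B,\label{stepc}\\
\mathsf g&\ge\bar{\mathsf g}+\alpha\log(4/3)\,(\bar{\mathsf q}-2\bar\beta-3K/y_0),\label{stepg}
\end{align}
and with $\mathsf q\ge\bar{\mathsf q}$ and $\mathsf v\le(1+\alpha)\bar{\mathsf v}$.
\end{lemma}

\begin{proof}
Give the index $i$ to all objects belonging to the $i$th scheme, including those of Section~\ref{sec:test}. The kernels $k_i,\hat k_i,\tilde k_i$ and the event $E_i$ are $\cF_{a_i+3n}$-measurable. So they are unaffected by swaps in the later windows.

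\emph{Pairs.} Let $i$ be odd. Given $\zeta$, draw $\ell$ from $k_i$ and $\ell^*$ from $k_{i+1}$ independently. Put $\zeta^*:=\zeta^{\Phi_{\ell^*}}$ and $\zeta'':=(\zeta^*)^{\Phi_\ell}$. Call the pair \emph{cheap} if
\[
\chi^{\mathrm{pair}}:=\log\frac{p_{b'}(\zeta)\,k_{i+1}(\zeta,\ell^*)}{p_{b'}(\zeta^*)\,\tilde k_{i+1}(\zeta^*,\ell^*)}
+\log\frac{p_{b'}(\zeta^*)\,k_i(\zeta,\ell)}{p_{b'}(\zeta'')\,\tilde k_i(\zeta'',\ell)}\le y_1.
\]
Both $k_i$ and $\tilde\chi_i$ take the same values at $(\zeta^*,\ell)$ as at $(\zeta,\ell)$. Apply Lemma~\ref{lem:cost}(a) at $\zeta$ and at $\zeta^*$ to get
\[
\chi^{\mathrm{pair}}\le\tilde\chi_{i+1}+Y_{r_{i+1},b'}(\zeta)+\tilde\chi_i+Y_{r_i,b'}(\zeta^*).
\]
The last term is not evaluated at a sample of $\mu$. However, Lemma~\ref{lem:cost}(a),(b) and (A4) give
\[
\sP\big(\tilde\chi_{i+1}\le3y_0,\ Y_{r_{i+1},M}(\zeta)\le y_0,\ Y_{r_i,b'}(\zeta^*)>y_0e^{4y_0}\big)
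\le e^{4y_0}\frac{K}{y_0e^{4y_0}}=\frac K{y_0}.
\]
Each of $Y_{r_{i+1},b'}(\zeta)$ and $Y_{r_{i+1},M}(\zeta)$ exceeds $y_0$ with probability at most $K/y_0$. Hence
\begin{equation}\label{cheap}
\sP(\text{the pair is not cheap})\le\beta_i+\beta_{i+1}+3K/y_0.
\end{equation}

\emph{The new kernel.} Group the indices as $\{1,2\},\{3,4\},\dots$. Choose $i$ uniformly from $\{1,\dots,B\}$. Draw labels independently from the $i$th scheme and from its partner, and toss a coin with success probability $\alpha$. If the coin succeeds and the pair is cheap, output the pair of labels, and perform both sets of swaps. Otherwise, output $i$ with its own label, and perform only its swaps. This defines an $\cF_{b'}$-measurable kernel $k$. For single labels, and for pair labels with $i$ odd, respectively,
\[
k(\zeta,(i,\ell))\le\tfrac1Bk_i(\zeta,\ell),\qquad k(\zeta,(i,\ell,\ell^*))\le\tfrac2Bk_i(\zeta,\ell)k_{i+1}(\zeta,\ell^*).
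\]

\emph{The new decoder.} Let $\hat\imath(\zeta')$ be the least $i$ with $\zeta'\in E_i$, or $0$ if there is none. Set
\begin{align*}
\hat k(\zeta',(i,\ell))&:=\tfrac13\big(\tfrac1B+\one\{\hat\imath(\zeta')=i\}\big)\hat k_i(\zeta',\ell),\\
\hat k(\zeta',(i,\ell,\ell^*))&:=\tfrac2{3B}\,\tilde k_i(\zeta',\ell)\,\tilde k_{i+1}((\zeta')^{\Phi_\ell},\ell^*).
\end{align*}
The total mass is at most one, as is seen by summing over $\ell^*$ first.

\emph{The cost.} Let $(i,\ell)$ be the chosen index and its label, whether or not a pair is output. Let $\chi^{(i)}$ be the value of \eqref{chi} for the $i$th scheme at time $a_i+n$. Put
\[
\chi^\circ:=\chi^{(i)}+Y_{a_i+n,b'}(\zeta)+\log3-\one\{\hat\imath(\zeta^{\Phi_\ell})=i\}\log B.
\]
If a single label is output, then $\chi_{b'}\le\chi^\circ$ by Lemma~\ref{lem:cost}(a). If a pair is output, then
\[
\chi_{b'}\le y_1+\log3\le\chi^\circ+y_1+\log B+(\chi^{(i)})^-.
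\]
The coin is independent of everything else. So Lemma~\ref{lem:cost}(c) and the choice of $\alpha$ give $\sE\chi_{b'}\le\sE\chi^\circ+1$. The events $E_j$ with $j<i$ are unaffected by the swaps in window $i$. Thus \eqref{alarm} gives
\[
\sP(\hat\imath(\zeta^{\Phi_\ell})=i\mid i)\ge\beta_i-\sum_{j\le i}\mathsf e_j\ge\beta_i-B\bar{\mathsf e}.
\]
This proves \eqref{stepc}.

\emph{The gain.} Let $u_1$ and $u_2$ be the values of $u$ for the two members of a group. Each member is the chosen one with probability $1/2$, and cheapness does not depend on this choice. Therefore
\[
\mathsf g-\bar{\mathsf g}=\alpha\,\sE\Big[\log\frac{1+u_1+u_2}{\sqrt{(1+u_1)(1+u_2)}},\ \text{the pair is cheap}\Big].
\]
By the arithmetic--geometric mean inequality, the logarithm is nonnegative, and it is at least $\log(4/3)$ when $u_1+u_2\ge1$. Now \eqref{cheap} gives \eqref{stepg}. The bounds on $\mathsf q$ and $\mathsf v$ are immediate from the construction.
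\end{proof}

\subsection{Proof of Theorem~\ref{thm:plant}}
Put $\rho':=10^{-4}\rho$. Choose $B$, and then $y_0$, so that
\[
\frac{K+4}{\log B}\le\frac{\rho'}2,\qquad B\Big(e^{-y_0}+\frac{7+40K\log3B}{y_0}\Big)\le\frac{\rho'}2.
\]
In particular, $K/y_0\le\rho'$. Set
\[
\sigma:=\min\Big\{\frac\alpha{\log3B},\frac\rho{100},e^{-4y_0}\Big\},\qquad
m:=\Big\lfloor\frac{\tau\log M}{2\alpha}\Big\rfloor,\qquad J:=\Big\lfloor\frac{\log M}{2\log3B}\Big\rfloor.
\]
Then $m\le J$. All statements below hold for $M$ large.

\emph{Choice of scales.} For $n\le4\sqrt M$, let $\bar f(n)$ and $\bar g(n)$ be the averages of $f(s,s+n)$ and $g(s,s+n)$ over $0\le s\le M-4\sqrt M$. Put
\[
\Delta(n):=2\big(\bar f(n)-\bar f(4n)\big)+3\big(\bar g(4n)-\bar g(n)\big)\ge0.
\]
By monotonicity, $\sum_{j<J}\Delta((3B)^j)\le5K\log M\le20KJ\log3B$. The range $0\le j<J$ contains at least $J/(2m)$ disjoint runs of $m$ consecutive integers. So there are scales $n_j=n_0(3B)^j$, $0\le j\le m$, with
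\begin{equation}\label{scales}
n_m\le\sqrt M,\qquad\frac1m\sum_{j<m}\Delta(n_j)\le40K\log3B.
\end{equation}

\emph{The recursion.} The scheme of level $0$ on $(a,a+n_0]$ has two labels. It swaps at $a+1$ if that index is admissible, and otherwise does nothing. Its decoder is a fair coin. By (A3), (A4) and the factorization in the proof of Lemma~\ref{lem:cost}(a), its cost is at most $2K+1$. Lemma~\ref{lem:step} then defines schemes of level $j$ on the windows $(a,a+n_j]$ with $a\ge\sqrt M$ and $a+n_j<M$.

Let $a^{(m)}$ be uniform on the integers in $[\sqrt M,M-5\sqrt M]$. Given $a^{(j+1)}$, let $a^{(j)}$ be the left end of a uniformly chosen one of its $B$ subwindows. Let $\mathsf c_j,\beta_j,\mathsf e_j,\mathsf g_j,\mathsf q_j,\mathsf v_j$ be the quantities of the level-$j$ scheme, averaged over its position $a^{(j)}$. They satisfy the inequalities of Lemma~\ref{lem:step}, with level $j+1$ on the left and level $j$ on the right.

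Every shift of $a^{(j)}$ by at most $\sqrt M$ is within $O(M^{-1/2})$, in total variation, of the uniform law on $[0,M]$. Hence $\mathsf q_j\ge\mathsf q_0\ge\rho/2$. For the same reason, the average over $a^{(j)}$ of the bound in Lemma~\ref{lem:signal} is at most $7+\Delta(n_j)$. By \eqref{alarm} and \eqref{scales}, $\frac Bm\sum_{j<m}\mathsf e_j\le\rho'/2$.

Now sum \eqref{stepc} over the levels. Since $\mathsf c_0\le2K+1$, and $\mathsf c_m\ge-K-1$ by Lemma~\ref{lem:cost}(c), we obtain
\begin{equation}\label{betasmall}
\frac1m\sum_{j<m}\beta_j\le\frac{K+3+(3K+2)/m}{\log B}+\frac{\rho'}2\le\rho'.
\end{equation}
Choose $j\in[m/2,m)$ with $\beta_j\le3\rho'$. Summing \eqref{stepg} up to this level gives
\[
\mathsf g_j\ge\alpha\log(4/3)\,(m\rho/4-5m\rho')\ge\alpha\rho m/15.
\]

\emph{Conclusion.} Run the level-$j$ scheme at the random position $a^{(j)}$, and let $\Phi$ be its set of swaps. We have $\sE|\Phi|\le e^{\alpha m}$. Hence $\sE(\log(1+u)-\alpha m)^+\le2$, and
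\[
\mathsf g_j\le\alpha\rho m/30+\alpha m\,\sP\big(\log(1+u)>\alpha\rho m/30\big)+2.
\]
So the last probability is at least $\rho/40$. With $r:=a^{(j)}+2n_j$, define
\[
F:=\big\{\log(1+u)>\alpha\rho m/30,\ \ |\Phi|\le e^{2\alpha m},\ \ \tilde\chi\le3y_0,\ \ Y_{r,M}(\zeta)\le y_0\big\}.
\]
Then $\sP(F)\ge\rho/40-e^{-\alpha m}-4\rho'\ge\sigma$. On $F$ we have $M^{\sigma\tau}\le u\le|\Phi|\le M^\tau$. Finally, apply Lemma~\ref{lem:cost}(a),(b) with the kernel $\tilde k$, conditionally on $a^{(j)}$. It gives $\sP(F,\zeta^\Phi\in\cdot\,)\le e^{4y_0}\mu$. \qed

\section{Proof of our result on killed walks}\label{sec:killed}

In this section, constants depend only on $d$, $\kappa$ and $\rho$, and $N$ is large.

\subsection{Elementary estimates}
Let $w^k(x,y)$ be the total weight of the $k$-step paths from $x$ to $y$. By \eqref{rows}, $\sum_yw^k(x,y)\le e^{-\kappa k}$. Also $\sum_zw(x,z)Z(x+z)\le Z(x)$, with equality off $A$. Consequently,
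\begin{equation}\label{harnack}
Z(x)\ge\kappa^{|x-y|}Z(y),\qquad\kappa^{\dist(x,A)}\le Z(x)\le e^{-\kappa\dist(x,A)}.
\end{equation}
Let $Q_x$ be the h-transform of $w$ by $Z(\cdot)$. This is the chain $X$ that starts at $x$, has transition probabilities $w(y,z)Z(y+z)/Z(y)$, and stops at the hitting time $H$ of $A$. For any set $D$,
\begin{equation}\label{tail}
Q_x(k\le H,\ X_k\in D)\le e^{-\kappa k}\sup_{y\in D}Z(y)/Z(x).
\end{equation}
By \eqref{harnack} and \eqref{tail}, $Q_x[H]\le C\dist(x,A)$. Similarly, from any starting point, the mean time spent in a set of diameter $R$ is at most $C(R+1)$. Let $\nu(y)$ be the number of visits to $y$ before $H$. Then $Q_x[\nu(y)]\le C\,Q_x(\nu(y)\ge1)$.

We will use the resolvent identity both for $w$ and for restrictions of $w$ to smaller families of paths. Let $f(x)$ be the total weight of the paths from $x$ to some target, and let $\mathsf G$ be the Green function of the family of paths in question. Change finitely many rows outside the target, and mark the new quantities with a prime. Then
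\begin{equation}\label{resolvent}
f'(x)=f(x)+\sum_y\mathsf G'(x,y)f(y)\,D_yf,\qquad D_yf:=\sum_{z\in U}\big(w'(y,z)-w(y,z)\big)\frac{f(y+z)}{f(y)}.
\end{equation}
Since $f(y)\ge\kappa f(y+z)$, we have $|D_yf|\le2/\kappa$. Terms with $f(y)=0$ vanish.

Suppose that only the row at $y$ changes. Diagonal Green functions lie in $[1,C]$. So $\mathsf G'(x,y)/\mathsf G(x,y)=\mathsf G'(y,y)/\mathsf G(y,y)$ lies in $[c,C]$, and $\mathsf G(x,y)f(y)\le Cf(x)$. Using \eqref{resolvent} in both directions, we get
\begin{equation}\label{onerow}
c\le f'(x)/f(x)\le C.
\end{equation}
For $f=Z(\cdot)$ we get, more precisely,
\begin{equation}\label{influence}
\Big|\log\frac{Z'(x)}{Z(x)}\Big|\le C\,Q_x[\nu(y)],\qquad\log^+\frac{Z'}Z\le C\,Q_o[\nu(y)]\,(D_yZ)^+.
\end{equation}

Recall the following concentration inequality \cite[Theorem~6.7]{BLM}. Let $V$ be a function of independent variables, and let $V_i$ be its infimum over the $i$th variable. If $\sum_i(V-V_i)^2\le v$ everywhere, then $\PP(V-\EE V>t)\le e^{-t^2/(2v)}$. By approximation, it applies to $\pm\log Z(x)$. By \eqref{influence}, we may take $v=C\dist(x,A)$. Hence
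\begin{equation}\label{conc}
\PP\big(|\log Z(x)-\EE\log Z(x)|>t\big)\le2\exp\{-ct^2/\dist(x,A)\}.
\end{equation}

\subsection{Cutting the path into segments}\label{sec:layers}
Define the deterministic function $\phi(y):=\EE\log Z(y)-\EE\log Z$. By \eqref{harnack}, it has bounded increments. It vanishes at the origin and attains its maximum $\phi^*\in[cN,CN]$ on $A$. Choose $C_1$ so that $Q_o(H>C_1N)\le e^{-N}$ in every environment. Let $\mathbb B:=\{y:|y|\le C_1N\}$, and let
\[
\Omega_1:=\{|\log Z(y)-\EE\log Z(y)|\le N^{0.6}\text{ for all }y\in\mathbb B\}.
\]
By \eqref{conc}, $\PP(\Omega_1^c)\le e^{-N^{0.1}}$. Put
\[
L:=N^{0.9},\qquad L':=\lceil5L/\kappa\rceil,\qquad M:=\lfloor\phi^*/L\rfloor-1,\qquad\phi_s:=(s+\iota)L.
\]
The offset $\iota\in\{0,\frac14,\frac12,\frac34\}$ will be chosen in Section~\ref{sec:end}. Note that $M$ is of order $N^{0.1}$.

For a path from $0$ to $A$, let $T_0:=0$ and $T_M:=H$. For $1\le s<M$, let $T_s$ be the first time that $\phi\ge\phi_s$, and let $x_s:=X_{T_s}$. The \emph{segment} $\gamma_s$ is the part of the path between $T_{s-1}$ and $T_s$. Call the path \emph{regular} if it stays in $\mathbb B$ and, for each $s\ge2$, the segment $\gamma_s$ stays in $\{\phi\ge\phi_{s-1}-L/4\}$.

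The process $1/Z(X_k)$ is a $Q_o$-supermartingale. So the chance that $\log Z(X_k)$ drops by $t$ after a stopping time is at most $e^{-t}$. It follows that
\begin{equation}\label{regular}
Q_o(\text{the path is not regular})\le e^{-N}+Me^{-L/5}\qquad\text{on }\Omega_1.
\end{equation}
Moreover, \eqref{tail} shows that on $\Omega_1$, for $x\in\mathbb B$,
\begin{equation}\label{slab}
Q_x\big(k\le H,\ X_k\in\mathbb B,\ \phi(X_k)\le\phi(x)+3L\big)\le e^{-\kappa k+4L}.
\end{equation}

Let $\Gamma$ be the set of regular paths, which is nonempty by \eqref{regular}. Let $\hat Z$ be its total weight, and let $P^\eta$ be $Q_o$ conditioned on $\Gamma$. Regular paths are the paths of a weighted chain whose state is a site together with the number of the current segment. Let $\hat G$ be the Green function of this chain. Let $f_t(\cdot)$ be the total weight of the regular continuations up to time $T_t$ that end at the observed value of $x_t$. For $t=M$ the endpoint in $A$ is free, so $f_M(0)=\hat Z$.

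For $2\le s\le M-1$, define the \emph{core}
\[
C_s:=\{y\in\mathbb B:\phi_{s-1}+L/4\le\phi(y)<\phi_{s-1}+L/2\}.
\]
A regular path can visit $C_s$ only during its $s$th segment. So each site of a core is a single state of the chain.

Let $\eta_s$ consist of the rows in $\{\phi_{s-1}\le\phi<\phi_s\}$, an extra independent row $\tilde w_s$, and an independent uniform variable $V_s\in\{1,\dots,L'\}$. Here the lower limit is omitted for $s=1$ and the upper limit for $s=M$. Say that $s$ is \emph{marked} if $T_{s-1}+V_s<T_s$ and $y_s:=X_{T_{s-1}+V_s}\in C_s$. If $s$ is marked, the swap at $s$ exchanges the row at $y_s$ with $\tilde w_s$. Otherwise it does nothing.

We are now in the setting of Section~\ref{sec:plant}. Condition (A1) holds with $K\ge11d$, since weights are products over segments. Condition (A2) holds because no segment can visit an earlier core.

\subsection{Local ratios do not depend on the target}
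One row of an RWRE need not dominate another. So the sign of $D_yf$ depends on $f$, and we must show that it is the same for all relevant targets. Fix $\eps\in(0,1)$, to be chosen in terms of $d,\kappa,\rho$. Let $\Omega_2$ be the event that
\begin{equation}\label{ratio}
\max_{z\in U}\Big|\frac{f(y_s+z)}{f(y_s)}-\frac{Z(y_s+z)}{Z(y_s)}\Big|\le\frac\eps4
\end{equation}
for every marked $s$, for every $f=f_t$ with $t\ge s$, and for every $f=\hat G(\cdot,y_t)$ with $t>s$ marked.

\begin{lemma}\label{lem:ratios}
$\mu(\Omega_2^c)\le N^{-1/2}$.
\end{lemma}

\begin{proof}
Fix an environment in $\Omega_1$. Let $\Psi\ge0$ be a function of the path, and let $T$ be a stopping time with $Q_o[\Psi\mid X_0,\dots,X_T]\le C$. Let $Q^\Psi$ be $Q_o$ biased by $\Psi$. The relative entropy of $Q^\Psi$ with respect to $Q_o$, up to time $T$, is at most $\log(C/Q_o[\Psi])$. Use the chain rule and Pinsker's inequality. They show that the $Q^\Psi$-mean number of times $k<T$ at which the two conditional step laws differ by at least $\kappa\eps/4$ in $\ell^1$ is at most
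\begin{equation}\label{pinsker}
C\log(C/Q_o[\Psi]).
\end{equation}

First take $\Psi=\one\{\text{regular},\,x_t=v\}$ and $T=T_t$. From a site $y$ of a core, the step law of $Q^\Psi$ before $T$ is $w(y,z)f_t(y+z)/f_t(y)$. So every visit to a core at which the inequality in \eqref{ratio} fails for $f_t$ is counted by \eqref{pinsker}. By \eqref{regular}, $Q_o[\Psi]\ge P^\eta(x_t=v)/2$. Multiply \eqref{pinsker} by $P^\eta(x_t=v)$ and sum over $v$. The $P^\eta$-mean number of such visits is therefore at most $C\log N$. A given time is marked with probability at most $1/L'$. Summing over $t$, these targets contribute at most $CM(\log N)/L$ to the probability of $\Omega_2^c$.

Next take $\Psi=\one\{\text{regular}\}\,\nu(y')$ with $y'\in C_t$, and $T=T_{t-1}$. The step law is now the one given by $f=\hat G(\cdot,y')$. Let $m(y')$ be the $P^\eta$-mean of $\nu(y')$. Then $Q_o[\Psi]\ge m(y')/2$ and $\sum_{y'}m(y')\le CN$. Consider pairs of visits to different cores such that the inequality in \eqref{ratio} fails at the earlier one, with the later one as target. Their mean number is at most
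\[
C\sum_{y'}m(y')\log(C/m(y'))\le CN\log N.
\]
Both times of a pair are marked with probability at most $(L')^{-2}$. So these targets contribute at most $CN(\log N)/L^2$. Both contributions are $O(N^{-0.8}\log N)$, and $\PP(\Omega_1^c)$ is smaller still.
\end{proof}

\subsection{The effect of admissible swaps}
Write $D_sf$ for $D_{y_s}f$ with new row $\tilde w_s$. Define
\[
\cA:=\{s:\ s\text{ is marked and }D_sf_s\ge2\eps\}.
\]
Then $\{s\in\cA\}\in\cF_s$. On $\Omega_2$, we have $|D_sf-D_sZ|\le\eps/2$ for all the functions $f$ in \eqref{ratio}. Thus, for marked $s$,
\begin{equation}\label{positive}
D_sZ\ge3\eps\ \Longrightarrow\ s\in\cA\ \Longrightarrow\ D_sf\ge\eps\text{ for all these }f\qquad\text{on }\Omega_2.
\end{equation}

\begin{lemma}\label{lem:hyp}
Conditions \textup{(A3)} and \textup{(A4)} hold, with $K$ depending only on $d,\kappa,\eps$.
\end{lemma}

\begin{proof}
The quantity $p_s$ is the weight of $\gamma_{\le s}$ divided by $f_s(0)$. By \eqref{onerow}, the swap at a marked $s$ changes $\log p_s$ by at most $C\nu(y_s)+C$. Let $\nu_k$ count the visits to $X_k$ at times $\ge k$. Consider the times $k\in(T_{s-1},T_{s-1}+L']$ with $X_k\in C_s$. Counting pairs of visits shows that $\sum_k\nu(X_k)\le2\sum_k\nu_k$ over these times. The conditional mean of $\nu_k$ is $\hat G(X_k,X_k)\le C$. So $\mu[\nu(y_s),\ s\text{ marked}]\le C$, and (A3) follows.

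Now let $s<t$ and $\Phi\subset\cA\cap[1,s]$. The weight of the paths from $x_s$ to $x_t$ is not affected by these swaps. By \eqref{resolvent},
\[
\frac{P^\eta(x_s\mid x_t)}{P^{\eta^\Phi}(x_s\mid x_t)}=\frac{f_t'(0)/f_t(0)}{f_s'(0)/f_s(0)}
=\frac{1+\sum_{i\in\Phi}\hat G'(0,y_i)\frac{f_t(y_i)}{f_t(0)}D_if_t}{1+\sum_{i\in\Phi}\hat G'(0,y_i)\frac{f_s(y_i)}{f_s(0)}D_if_s}.
\]
On $\Omega_2$ we have $D_if_s\ge\eps$, and always $D_if_t\le2/\kappa$. So on $\Omega_2$ the ratio is at most $2R^*/(\kappa\eps)$, simultaneously for all $\Phi$, where
\[
R^*:=\max_{k<T_s}\frac{f_t(X_k)/f_t(0)}{f_s(X_k)/f_s(0)}\ge1.
\]
Given $(\eta,x_s,x_t)$, the path up to time $T_s$ is the h-transform by $f_s$. The process inside the maximum is therefore a nonnegative supermartingale started at one. Hence $\mu(R^*\ge r)\le1/r$ and $\mu[\log R^*]\le1$. Off $\Omega_2$, we use the bound $Y_{s,t}\le CM$ from \eqref{onerow}. Since $MN^{-1/2}\le1$, (A4) follows from Lemma~\ref{lem:ratios}.
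\end{proof}

\begin{lemma}\label{lem:gain}
On $\Omega_2$, for every $\Phi\subset\cA$,
\[
c\sum_{s\in\Phi}P^\eta\big(\text{the path visits }y_s\big)\le\log\hat Z(\zeta^\Phi)-\log\hat Z(\zeta)\le C|\Phi|.
\]
Here the probability refers to a fresh path, with the sites $y_s$ held fixed.
\end{lemma}

\begin{proof}
The upper bound is \eqref{onerow}. For $j\in\Phi$, the value $\hat G'(0,y_j)$ is not affected by later swaps, and the swap at $j$ changes it by a bounded factor. Apply \eqref{resolvent} and \eqref{positive} to the earlier swaps to get
\[
\hat G'(0,y_j)\ge c\Big(\hat G(0,y_j)+\eps\sum_{i\in\Phi,\,i<j}\hat G'(0,y_i)\hat G(y_i,y_j)\Big).
\]
In the same way, $\hat Z'\ge\hat Z+\eps\sum_{j\in\Phi}\hat G'(0,y_j)f_M(y_j)$. Iterating these inequalities,
\begin{align*}
\frac{\hat Z'}{\hat Z}&\ge1+\sum_{r\ge1}\ \sum_{j_1<\dots<j_r\text{ in }\Phi}(c\eps)^r\,\frac{\hat G(0,y_{j_1})\hat G(y_{j_1},y_{j_2})\cdots\hat G(y_{j_{r-1}},y_{j_r})f_M(y_{j_r})}{\hat Z}\\
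&=P^\eta\Big[\prod_{j\in\Phi}\big(1+c\eps\,\nu(y_j)\big)\Big].
\end{align*}
\emph{Explanation}: the cores are visited in order, so each fraction is the mean of $\nu(y_{j_1})\cdots\nu(y_{j_r})$. Jensen's inequality now gives the lower bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:killed}}\label{sec:end}
Suppose that $\cE(I)\ge\rho N$. Let $I'$ be $I$ enlarged on both sides by the bound on $|\log Z^y-\log Z|$ from \eqref{onerow}. The old and new rows are exchangeable, so
\[
\sum_y\EE\big[(\log^+(Z^y/Z))^2,\ \log Z\in I'\big]\ge\rho N/2.
\]
Say that $y$ is \emph{sensitive} for a new row if
\[
\log Z\in I',\qquad Q_o(\nu(y)\ge1)\ge2\eps,\qquad D_yZ\ge3\eps.
\]
By \eqref{influence}, $(\log^+(Z^y/Z))^2\le C\,Q_o[\nu(y)]\,(\eps+\one\{y\text{ is sensitive}\})$. Also $\sum_yQ_o[\nu(y)]\le CN$. So we can fix $\eps$ and $\rho_1>0$ such that
\begin{equation}\label{sensitive}
\EE\,Q_o\big[\#\{k<H:X_k\text{ is sensitive for an independent row}\}\big]\ge\rho_1N.
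\end{equation}

Irregular paths, paths longer than $C_1N$ and the event $\Omega_1^c$ contribute $o(N)$ to \eqref{sensitive}. By \eqref{slab}, so do paths for which some segment $\gamma_s$ with $2\le s<M$ has more than $L'$ steps. Again by \eqref{slab}, so do the visits to $\{\phi<2L\}\cup\{\phi>\phi^*-3L\}$. The rest of $\mathbb B$ is covered by the cores of the four offsets. Choose an offset whose cores contribute at least $\rho_1N/5$.

On $\Omega_1\cap\Omega_2$, let $\cG$ be the set of marked $s$ such that $y_s$ is sensitive for $\tilde w_s$. Off this event, let $\cG:=\emptyset$. Then $\cG\subset\cA$ by \eqref{positive}. Each of the remaining visits is marked with probability $1/L'$. By \eqref{regular} and Lemma~\ref{lem:ratios},
\[
\mu[|\cG|]\ge\rho_1N/(6L')-o(M)\ge\rho_2M
\]
for a constant $\rho_2\in(0,1)$.

Let $\sigma$ be given by Theorem~\ref{thm:plant} for $K$ and $\rho_2$, and apply that theorem with some $\tau\le\sigma$. On the event $F$, the set $\cG$ is nonempty, so $\Omega_1\cap\Omega_2$ occurs. By \eqref{regular}, $\log\hat Z(\zeta)\in I'':=I'+[-1,1]$, and each $y_s$ with $s\in\cG$ is visited with $P^\eta$-probability at least $\eps$. By Lemma~\ref{lem:gain}, $\log\hat Z(\zeta^\Phi)$ lies in
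\[
I_\tau:=I''+[cM^{\sigma\tau},CM^\tau]
\]
on $F$. The last assertion of Theorem~\ref{thm:plant} now gives $\mu(\log\hat Z\in I_\tau)\ge\sigma^2$.

Take $\tau_i:=(\sigma/2)^i$, and let $k:=\lfloor\sigma^{-2}\rfloor+1$. Suppose that $I$ has length at most $M^{\tau_{k+1}}$. Since $\sigma\tau_i=2\tau_{i+1}$, the intervals $I_{\tau_1},\dots,I_{\tau_k}$ are disjoint for large $N$. Their probabilities add up to more than one, which is absurd. As $M$ is of order $N^{0.1}$, the theorem follows. \qed

\section{Proof of our results on RWRE}\label{sec:rwre}

Let $w$ be as in \eqref{wrwre}, and let $G:=\sum_{k\ge0}w^k$, with no stopping at $A$. For $\xi'\in\mathcal D$, put
\[
\psi(\xi'):=I_q(\xi')+\Lambda_q(\theta)-\ip\theta{\xi'},\qquad J_\bullet(\xi'):=I_\bullet(\xi')+\Lambda_q(\theta)-\ip{\theta_o}{\xi'}\quad(\bullet=q,a).
\]
Then $J_q=\psi+\ip\vartheta\cdot$. The function $\psi$ is continuous and nonnegative, and its zero set is $\partial\Lambda_q(\theta)$. By Definition~\ref{def:strong} and compactness, there is a $b>0$ such that
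\begin{equation}\label{gap}
\psi(\xi')\le b\quad\Longrightarrow\quad J_a(\xi')\le J_q(\xi')-b.
\end{equation}
We have $Z\ge\sum_yw^n(0,y)Z(y)$. So \eqref{lower}, \eqref{harnack} and $\psi(\xi)=0$ give
\begin{equation}\label{Zlower}
\log Z\ge-n\ip\vartheta\xi-o(n)\qquad\text{almost surely and in mean.}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:influence}}
We choose $\eps$ small, then $R$ large, and then let $n\to\infty$. Constants without subscripts do not depend on $\eps$ or $R$. Let $F:=\{\log Z\in I\}$, so that $\PP(F)\ge\eps_o$. We will estimate from both sides the sum
\[
\Sigma:=\sum_{y\in\Z^d}\sum_{|v|\le R}e^{-RJ_a(v/R)}\,\EE\Big[\frac{G(0,y)Z(y+v)}Z,\ F\Big].
\]

\emph{Step 1: the path rarely meets unusually good blocks.} Call $y$ \emph{rich} if, for some $v$ with $|v|\le R$,
\[
w^R(y,y+v)>e^{-RJ_q(v/R)+\eps R}.
\]
The probability that a given cube of side $R$ contains a rich site tends to zero as $R\to\infty$. Indeed, take a net of mesh $\eps'R$ in the cube, with a number of points that is bounded in $R$. If $y_0$ is in the net and $j:=|y-y_0|\le\eps'R$, then $w^R(y,y+v)\le\kappa^{-j}w^{R+j}(y_0,y+v)$. Apply \eqref{upper} at the points of the net, and use the uniform continuity of $J_q$, with $\eps'$ small.

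Tile $\Z^d$ with such cubes. The events that they contain rich sites have a fixed finite range of dependence, measured in cubes. There are at most $C^m$ connected sets of $m$ cubes containing the origin. So, for large $R$ and with probability tending to one as $m\to\infty$, each of these sets has at most $\eps m$ cubes with a rich site. A path of at most $Cn$ steps lies in such a set with $m\le Cn/R$. The mean time that $Q_o$ spends in a cube, once it is entered, is at most $CR$. Hence
\begin{equation}\label{rich}
\EE\,Q_o\big[\#\{k<H:X_k\text{ is rich}\}\big]\le C\eps n.
\end{equation}

\emph{Step 2: lower bound on $\Sigma$.} For $r\in[0,R)$, let $y_j:=X_{r+jR}$ for $0\le j\le m$, where $m$ is the number of complete blocks of $R$ steps between times $r$ and $H$. Let $v_j:=y_{j+1}-y_j$. We have $m\ge cn/R$ and $Q_o[m]\le Cn/R$. By \eqref{rich}, we can choose $r$ so that the mean number of rich $y_j$ with $j<m$ is at most $C\eps n/R$.

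The $Q_o$-probability of the sequence $(y_0,\dots,y_m)$ is at most $Z^{-1}\prod_jw^R(y_j,y_{j+1})$. Its entropy is at most $C(n/R)\log R$. Also $\sum_j\ip\vartheta{v_j}\ge n\ip\vartheta\xi-CR$. Combining these facts with \eqref{Zlower}, we get
\[
\EE\,Q_o\Big[\sum_{j<m}\big(-\log w^R(y_j,y_{j+1})-\ip\vartheta{v_j}\big)\Big]\le\eps n.
\]
Each summand is at least $-CR$. If $y_j$ is not rich, the summand is at least $R\psi(v_j/R)-\eps R$. So the mean number of blocks for which $y_j$ is rich or $\psi(v_j/R)>b$ is at most $C\eps n/R$.

For small $\eps$, the mean number of the other blocks on $F$ is therefore at least $c\eps_on/R$. By \eqref{gap}, each of them satisfies
\[
w^R(y_j,y_j+v_j)\le e^{-RJ_a(v_j/R)-(b-\eps)R}.
\]
The $Q_o$-mean number of blocks going from $y$ to $y+v$ is at most $G(0,y)w^R(y,y+v)Z(y+v)/Z$. We conclude that
\begin{equation}\label{Sigmalower}
\Sigma\ge c\,\eps_o\,e^{(b-\eps)R}\,n/R.
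\end{equation}

\emph{Step 3: upper bound on $\Sigma$.} Let $\Gamma_v$ be the set of $R$-step paths from $0$ that end within $\eps R$ of $v$. By \eqref{lower},
\begin{equation}\label{annealed}
\sum_{\varpi\in\Gamma_v}\EE\,w(\varpi)\ge e^{-RJ_a(v/R)-C\eps R}.
\end{equation}
Fix $y$, $v$ and $\varpi\in\Gamma_v$. For $|u|\le\eps R$, let $\varpi_u$ be the translate of $\varpi$ that starts at $y+u$. Let $\tilde w$ be an independent copy of $w$. Let $G_u$ and $Z_u$ be computed in the environment that equals $\tilde w$ on the sites of $\varpi_u$ and $w$ elsewhere. Since $\tilde w/w\ge\kappa$, Jensen's inequality gives
\[
G_u(0,y)Z_u(y+v)\ge\kappa^{t_u}\,G(0,y)Z(y+v).
\]
Here $t_u$ is the sum of the mean times spent on $\varpi_u$ by two paths: the $w$-weighted path from $0$ to $y$, and the chain $Q_{y+v}$.

Each of these spends mean time at most $CR$ within distance $2R$ of $y$. For the first path, this holds because $G(x,y)\ge\kappa^{2R}$ in that ball, while paths of $k$ or more steps have total weight at most $Ce^{-\kappa k}$. Hence $\sum_ut_u\le CR^2$. Since $d\ge2$, there are at least $c\eps^dR^2$ shifts $u$. So one of them, depending on $w$ but not on $\tilde w$, has $t_u\le C\eps^{-d}$. Averaging over $\tilde w$, we obtain
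\begin{equation}\label{surgery}
\EE\,w(\varpi)\ \EE\Big[\frac{G(0,y)Z(y+v)}Z,\ F\Big]\le C_\eps\sum_u\EE\Big[\frac{\tilde w(\varpi_u)\,G_u(0,y)Z_u(y+v)}Z,\ F\Big].
\end{equation}

We split the right side according to whether $Z_u\le2Z$. If so, replace $1/Z$ by $2/Z_u$ and drop $F$. The modified environment has the law of $w$. So this part of the $u$th term is at most $2\EE[w(\varpi_u)G(0,y)Z(y+v)/Z]$. By \eqref{harnack} and superharmonicity,
\[
\sum_{\varpi\in\Gamma_v}w(\varpi_u)Z(y+v)\le\kappa^{-2\eps R}Z(y+u)\le\kappa^{-3\eps R}Z(y).
\]
Furthermore,
\[
\sum_yG(0,y)Z(y)/Z\le\sum_k\min\{1,e^{-\kappa k}/Z\}\le Cn.
\]
So the sum of these parts over $y,v,\varpi,u$ is at most $CR^{2d}e^{C\eps R}n$.

If $Z_u>2Z$, bound the integrand by a constant $C_R$, using \eqref{harnack}, \eqref{onerow} and $G_u(0,y)Z_u(y)\le CZ_u$. Resample the rows on $\varpi_u$ one at a time. Every intermediate environment has the law of $w$. On $F$, its value of $\log Z$ lies in $I':=I+[-C_o,C_o]$, where $C_o:=C(R+1)$. The Chebyshev and Cauchy--Schwarz inequalities give
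\[
\PP(Z_u>2Z,\ F)\le CR\sum_{x\in\varpi_u}\EE\big[(\log Z^x-\log Z)^2,\ \log Z\in I'\big].
\]
So the sum of these parts over $y,v,\varpi,u$ is at most $C_R\,\cE(I')$.

Combining the two parts with \eqref{annealed} and \eqref{surgery},
\[
\Sigma\le C_\eps R^{2d}e^{C\eps R}n+C_{\eps,R}\,\cE(I').
\]
Choose $\eps$ so small that $(C+1)\eps<b/2$. Then choose $R$ so large that the first term is at most half of the right side of \eqref{Sigmalower}. It follows that $\cE(I')\ge\rho n$ for some $\rho>0$ and all large $n$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that an interval of length $n^c$ contains $\log h_n$ with probability greater than $\eps$. By \eqref{hZ}, the same is true of $\log Z$ and an interval of length $n^c+C$. By Proposition~\ref{prop:influence}, there is an interval $I$ of length at most $n^c+C'$ with $\cE(I)\ge\rho N$. Here $\rho$ and $C'$ do not depend on $n$ or $c$. For small $c$ and large $n$, this contradicts Theorem~\ref{thm:killed}. \qed

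\subsection{Proof of Corollary~\ref{cor:fixed}}
Let $x:=[n\xi]$ and $A_n:=\{x\}$. By the Markov property,
\[
\sum_ke^{\ip\theta x-k\Lambda_q(\theta)}P_o^\omega(X_k=x)=h_n(\theta,\omega)\,G(x,x),\qquad1\le G(x,x)\le C.
\]
Fix $0<\eps<\psi(0)$. Let $\mathcal K$ be the deterministic set of $k$ for which the summand is positive and $\psi(x/k)\le\eps$. It has $O(n)$ elements. By \eqref{upper}, the terms with $k\notin\mathcal K$ almost surely add up to an exponentially small amount. By \eqref{Zlower} and \eqref{hZ}, $h_n\ge e^{-o(n)}$.

Put $L_k:=\log P_o^\omega(X_k=x)$. With probability tending to one, $\log h_n$ differs from a deterministic number by at most $C\log n+\max_{k\in\mathcal K}|L_k-\EE L_k|$. Let $c$ be given by Theorem~\ref{thm:main} for probability $1/2$. Then this maximum is at least $n^c/3$ with probability at least $1/3$. A union bound gives a $k\in\mathcal K$ with
\[
\EE|L_k-\EE L_k|^p\ge\frac{(n^c/3)^p}{3|\mathcal K|}.
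\]
For $p:=2/c$ and large $n$, the $L^p$ norm is at least $n^{c/3}$. Neither $p$ nor $c$ depends on $\eps$. Letting $\eps$ tend to zero slowly with $n$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BC} G. Barraquand and I. Corwin, Random-walk in Beta-distributed random environment, \emph{Probab. Theory Related Fields} \textbf{167} (2017).

\bibitem{BatesChatterjee} E. Bates and S. Chatterjee, Fluctuation lower bounds in planar random growth models, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{56} (2020).

\bibitem{BMRS} R. Bazaes, C. Mukherjee, A. F. Ram\'irez and S. Saglietti, Quenched and averaged large deviations for random walks in random environments: the impact of disorder, arXiv:1906.05328.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} \textbf{43} (2015).

\bibitem{vdBK} J. van den Berg and H. Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} \textbf{3} (1993).

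\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford Univ. Press, 2013.

\bibitem{CH} P. Carmona and Y. Hu, On the partition function of a directed polymer in a Gaussian random environment, \emph{Probab. Theory Related Fields} \textbf{124} (2002).

\bibitem{Chatterjee} S. Chatterjee, A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} \textbf{47} (2019).

\bibitem{CSY} F. Comets, T. Shiga and N. Yoshida, Directed polymers in a random environment: path localization and strong disorder, \emph{Bernoulli} \textbf{9} (2003).

\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, \emph{J. Stat. Phys.} \textbf{51} (1988).

\bibitem{Elboim} D. Elboim, Small ball probabilities for the passage time in planar first-passage percolation, arXiv:2406.10971.

\bibitem{GRSZ} P. Groisman, A. F. Ram\'irez, S. Saglietti and S. Zaninovich, A universality property for large deviations of RWRE close to the axis, arXiv:2601.19024.

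\bibitem{JL} S. Junk and H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562.

\bibitem{NP} C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions, \emph{Ann. Probab.} \textbf{23} (1995).

\bibitem{Rockafellar} R. T. Rockafellar, \emph{Convex Analysis}, Princeton Univ. Press, 1970.

\bibitem{Varadhan} S. R. S. Varadhan, Large deviations for random walks in a random environment, \emph{Comm. Pure Appl. Math.} \textbf{56} (2003).

\bibitem{YilmazEq} A. Yilmaz, Equality of averaged and quenched large deviations for random walks in random environments in dimensions four and higher, \emph{Probab. Theory Related Fields} \textbf{149} (2011).

\bibitem{YilmazH} A. Yilmaz, Harmonic functions, h-transform and large deviations for random walks in random environments in dimensions four and higher, \emph{Ann. Probab.} \textbf{39} (2011), 471--506.

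\bibitem{YZ} A. Yilmaz and O. Zeitouni, Differing averaged and quenched large deviations for random walks in random environments in dimensions two and three, \emph{Comm. Math. Phys.} \textbf{300} (2010).

\bibitem{Zerner} M. P. W. Zerner, Lyapounov exponents and quenched large deviations for multidimensional random walk in random environment, \emph{Ann. Probab.} \textbf{26} (1998).

\end{thebibliography}

\end{document}
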